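\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\CV{\mathcal{V}}
\newcommand\CU{\mathcal{U}}
\newcommand\CB{\mathcal{B}}
\newcommand\CT{\mathcal{T}}
\newcommand\cok{\mathbf{Cok}}
\newcommand\bn{\mathbf{n}}
\newcommand\br{\mathbf{r}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Sur{\operatorname{Sur}}
\newcommand\Sol{\operatorname{Sol}}
\newcommand\Mult{\operatorname{Mult}}
\newcommand\rank{\operatorname{rank}}
\newcommand\tr{\operatorname{tr}}
\newcommand\cyc{\operatorname{cyc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
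\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Universality for cokernels of polynomials in random permutation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate square matrices of noncommutative integer Laurent polynomials at independent uniformly random $n\times n$ permutation matrices, and study the cokernels modulo a fixed integer as $n\to\infty$. After removing the trivial representation and restricting $n$ by congruences, we show that a limiting joint distribution exists if and only if, modulo each relevant prime, the matrices are full and share no irreducible factor with any $w-1$, where $w$ is a nontrivial word. We determine this limit. The coranks of the irreducible factors follow the laws of uniform square, symmetric, Hermitian or alternating matrices over finite fields. Special cases give the Cohen--Lenstra distribution, Wood's distribution for symmetric matrices, and the Nguyen--Van Peski distribution for matrix products. The proofs combine an entropy inequality with the factorization theory of free group algebras. As a corollary, the centered mod $p$ Betti numbers of random covers pulled back from a free group either converge in distribution or tend to infinity.
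\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Polynomials in several independent random matrices have been a central topic of random matrix theory since Voiculescu \cite{Voi} described their spectra by free probability. This description remains valid for matrices as sparse as uniformly random permutation matrices, by work of Nica \cite{Nica} and Bordenave--Collins \cite{BC}. Polynomials in permutation matrices are also of interest in their own right. They include the adjacency matrices of random regular graphs and random lifts, and the boundary maps of random finite covers.

An $n\times n$ integer matrix $X$ has an arithmetic invariant as well, its cokernel $\cok(X)=\Z^n/X\Z^n$. For a finite set of primes $P$ write $G[P]=G\otimes\prod_{p\in P}\Z_p$, and call a finite abelian group a \emph{$P$-group} if its order involves only primes of $P$. Wood \cite{W1} proved that if the entries of $X$ are iid and nonconstant modulo each $p\in P$, then $\cok(X)[P]$ converges to the \emph{Cohen--Lenstra distribution}, which gives a $P$-group $B$ the probability
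\begin{equation}\label{eq:CL}
\frac{c_P}{\#\Aut(B)},\qquad c_P=\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).
\end{equation}
Nguyen and Van Peski \cite{NVP} found the joint limit for products of such matrices, and proposed the study of general polynomials in several random matrices. There are now results on polynomials in one matrix \cite{CY,Lee} and refinements for products \cite{HNVP,Lvov}, all for matrices with independent entries. For permutation matrices the closest work concerns sums. M\'esz\'aros \cite{Mes} found the limiting distribution of the sandpile group for a sum of $d\ge3$ random permutation matrices, and for a sum of random perfect matchings. Huang \cite{Huang} computed the first moment over $\F_p$ for the closely related configuration model.

A few examples in two random permutation matrices $x,y$ show that no single law can be the answer in general. The matrix $1+x+y$ has no evident symmetry, while $x+x^{-1}+y+y^{-1}$ is symmetric. The matrix $x-x^{-1}+y-y^{-1}$ is alternating, so its corank has the parity of $n$. The corank of $1-x$ is the number of cycles of $x$, which is about $\log n$. A general polynomial may have factors of all these kinds, and may be equivalent to its transpose in a hidden way. This leads to two questions.
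\begin{enumerate}
\item[(Q1)] For which polynomials in random permutation matrices does the cokernel have a limiting distribution?
\item[(Q2)] What is the limit, and what is the joint limit for several polynomials in the same permutations?
\end{enumerate}

\subsection{Main results.}

Let $F$ be the free group on a finite set $S$. Let $\sigma=(\sigma_s)_{s\in S}$ be independent uniformly random permutations of $[n]$, so that $F$ acts on $[n]$ and on $\Z^n$. For a matrix $A$ over $\Z[F]$ or $\F_p[F]$, let $A(\sigma)$ be the block matrix obtained by substituting the permutation matrices, and let $A(1)$ be obtained by substituting $1$ for every generator. The trivial representation contributes the deterministic matrix $A(1)$. We remove it by passing to the matrix $A^\circ(\sigma)$ by which $A$ acts on the lattice $\Z^n_0$ of vectors with sum zero. If $A$ is square and $p\nmid\det A(1)$, then $A(\sigma)$ and $A^\circ(\sigma)$ have the same cokernel at $p$. The \emph{adjoint} $A^*$ is obtained by transposing $A$ and inverting all group elements, so that $A^*(\sigma)=A(\sigma)^T$.

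For a $d\times e$ matrix $A$ over a group ring $R$, we write $M_A=R^e/R^dA$ for the left module that it presents.

\begin{definition}\label{def:aperiodic}
Let $A$ be a matrix over $\F_p[F]$. Its \emph{inner rank} $\rho(A)$ is the least $k$ such that $A=BC$ where $C$ has $k$ rows. A $d\times d$ matrix is \emph{full} if $\rho(A)=d$. It is \emph{irreducible} if it is full, not invertible, and not a product of two noninvertible square matrices. Two matrices $A,B$ are \emph{similar} if $M_A\simeq M_B$. A full matrix is \emph{aperiodic} if none of its irreducible factors is similar to an irreducible factor of $w-1$ for any $w\in F\setminus\{1\}$.
\end{definition}

The irreducible factors of a full matrix are unique up to order and similarity; see Section \ref{sec:support}. Given square matrices $A_j$ and a set of primes under consideration, we call $n$ \emph{allowed} if it is not divisible by any of those primes modulo which some $A_j(1)$ is singular. Our first result answers (Q1).

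\begin{theorem}\label{thm:main}
Let $a\ge2$ and let $A_1,\ldots,A_k$ be square matrices over $\Z[F]$. Let $n\to\infty$ through integers of a fixed parity which are allowed for the primes dividing $a$. Then
$$\big(\cok(A_1^\circ(\sigma))\otimes\Z/a\Z,\ \ldots,\ \cok(A_k^\circ(\sigma))\otimes\Z/a\Z\big)$$
converges in distribution if and only if every $A_j$ is full and aperiodic modulo every prime $p\mid a$. If this condition fails for $A_j$ and $p$, then the corank of $A_j(\sigma)$ over $\F_p$ tends to infinity in probability.
\end{theorem}

There is no restriction on the degrees, the coefficients, the primes, or the relations among the $A_j$. Some restriction on $n$ is necessary. The parity matters for alternating matrices, and for a graph Laplacian $\det A^\circ(\sigma)$ is divisible by $n$.

We turn to (Q2). If $A$ is irreducible over $\F_p[F]$, then $K_A=\End(M_A)$ is a finite field which acts on the kernel of $A^\circ(\sigma)$. Let $r(A)$ be the dimension of this kernel over $K_A$. Only four laws occur for it.

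\begin{theorem}\label{thm:four}
For $1\le j\le k$ let $A_j$ be an irreducible aperiodic matrix over $\F_{p_j}[F]$, and suppose that $A_i$ is similar to neither $A_j$ nor $A_j^*$ when $i\ne j$. Condition on the signs of the $\sigma_s$, and let $n\to\infty$ through allowed integers of a fixed parity. Then $r(A_1),\ldots,r(A_k)$ are asymptotically independent. Each $r(A_j)$ has the same limiting distribution as the corank of a large uniformly random square matrix over $K_{A_j}$ of the following kind:
\begin{enumerate}[(i)]
\item with no symmetry, if $A_j$ is not similar to $A_j^*$;
\item symmetric, Hermitian or alternating otherwise, the type depending only on $A_j$.
\end{enumerate}
In the alternating case, the parity of the size of that matrix is determined by the parity of $n$ and the signs.
\end{theorem}

Given the coranks of all irreducible factors, only finitely many cokernels are possible in Theorem \ref{thm:main}. Formula \eqref{eq:limit} below gives all of their joint moments, and so describes the limit completely. In the basic cases the limit has a closed form. We call an irreducible matrix $A$ over $\F_p[F]$ \emph{absolutely irreducible} if $K_A=\F_p$.

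\begin{theorem}\label{thm:CL}
Let $A$ be a square matrix over $\Z[F]$ which is absolutely irreducible and aperiodic modulo every $p\in P$. Let $B$ be a $P$-group, and let $n\to\infty$ through allowed integers.
\begin{enumerate}[(a)]
\item If $A$ is not similar to $A^*$ modulo any $p\in P$, then $\P(\cok(A^\circ(\sigma))[P]\simeq B)$ converges to the Cohen--Lenstra probability \eqref{eq:CL}.
\item If $A=A^*$ and $2\notin P$, then it converges to
$$\frac{\#\{\text{symmetric perfect pairings }B\times B\to\Q/\Z\}}{|B|\cdot\#\Aut(B)}\prod_{p\in P}\prod_{i\ge0}(1-p^{-2i-1}).$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:prod}
Let $f_1,\ldots,f_k\in\Z[F]$ involve pairwise disjoint sets of generators, and suppose that each satisfies the hypotheses of Theorem \ref{thm:CL}(a). Then for any $P$-groups $B_1,\ldots,B_k$, with $B_0=0$, as $n\to\infty$ through allowed integers,
$$\P\big(\cok((f_1\cdots f_j)^\circ(\sigma))[P]\simeq B_j,\ 1\le j\le k\big)\longrightarrow c_P^k\prod_{j=1}^k\frac{\#\Sur(B_j,B_{j-1})}{\#\Aut(B_j)}.$$
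\end{theorem}

This is the distribution of \cite[Theorem 1.2]{NVP}. In particular it governs products of adjacency matrices of independent random $d$-regular digraphs in the permutation model, for fixed $d\ge3$ and at primes not dividing $d$. Example \ref{ex:examples} shows how the hypotheses can be checked.

Finally, over $\F_p$ we can treat matrices of any shape and any inner rank.

\begin{theorem}\label{thm:rank}
Let $A_1,\ldots,A_k$ be arbitrary matrices over $\F_p[F]$, and let $n\to\infty$ through integers of a fixed parity which are prime to $p$. Then either the nonnegative integers $n\rho(A_j)-\rank A_j(\sigma)$ converge jointly in distribution, or one of them tends to infinity in probability.

Consequently, let $Y$ be a finite connected CW complex with a homomorphism $\pi_1(Y)\to F$, and let $Y_n$ be the $n$-sheeted cover defined by $\sigma$. For each $i$ there is an integer $b_i$ such that $\dim H_i(Y_n;\F_p)-nb_i$ either converges in distribution or tends to infinity in probability.
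\end{theorem}

\begin{remark}
We obtain no rate of convergence, we treat only finitely many primes at a time, and we do not determine the fluctuations when a periodic factor is present.
\end{remark}

\subsection{Parallels with complex random matrices.}

By \cite{Nica,BC}, a self-adjoint polynomial in random permutation matrices has on $\Z_0^n\otimes\mathbb{C}$ the same limiting spectral measure and extreme eigenvalues as the same polynomial in Haar unitary matrices. These limits are deterministic. As explained in \cite{NVP}, the cokernel is closer to a local statistic of the smallest singular values, and such statistics are expected to depend only on a symmetry class. Theorem \ref{thm:four} is an arithmetic statement of this kind for all polynomials at once, with the class read off from the relation between each irreducible factor and its adjoint.

\subsection{Methods, moments and entropy.}

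We use the moment method of Wood \cite{W0,W1}, in three steps.
\begin{enumerate}[(i)]
\item A moment counts labelings of $[n]$ that satisfy local linear equations. Its exponential growth rate is the maximum of an entropy functional, which is a case of Bowen's $f$-invariant \cite{Bowen}. We bound the functional by Ar\i kan's polarization argument \cite{Ari,NT}, which is related to the doubling argument of \cite{GGMT}. As for Brascamp--Lieb inequalities \cite{BJ}, the extremizers are closed under convolution. For aperiodic matrices this forces them to be uniform on cosets of subgroups.
\item Laplace's method around an extremizer gives a Gaussian factor and a lattice index, as in the special cases of \cite{Huang,Mes}. In general the Gaussian factor is $1$, and the index is the order of a homology group of $F$ with coefficients in a space of functions. We show that only functions of degree at most two contribute. The quadratic ones produce the symmetry classes.
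\item The resulting moments do not always determine a distribution, so general results such as \cite{SW} do not suffice. We first determine the coranks of the irreducible factors, using Heath-Brown's argument \cite{HB} and an exact parity formula. Conditionally on these coranks, the moment problem is finite.
\end{enumerate}
The algebra rests on Cohn's theory of free ideal rings \cite{Cohn}. Ernst-West, Puder and Seidel \cite{EWPS} used it to study words in uniformly random elements of $\mathrm{GL}_n(\F_q)$, and the idea that the leading terms of a moment are indexed by ideals of minimal rank appears there.

\subsection{Plan of paper.}

Section \ref{sec:support} sets up the algebra, and Section \ref{sec:entropy} treats the entropy functional. We prove convergence of the moments in Section \ref{sec:count} and evaluate their limits in Section \ref{sec:cycles}. Theorems \ref{thm:main} and \ref{thm:four} are proved in Section \ref{sec:comparison}, Theorems \ref{thm:CL} and \ref{thm:prod} in Section \ref{sec:explicit}, and Theorem \ref{thm:rank} in Section \ref{sec:fp}.

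\section{Supporting lemmas}\label{sec:support}

From now on a \emph{module} is a finitely presented left $\Z[F]$-module which is killed by some positive integer. We put $\T=\Q/\Z$ and $\widehat G=\Hom(G,\T)$. For any $\Z[F]$-module $M$, the groups $H_1(F,M)$ and $H_0(F,M)$ are the kernel and cokernel of
$$M^S\to M,\qquad (m_s)\mapsto\sum_s(s-1)m_s,$$
and the higher homology groups vanish. When these groups are finite we set
$$\chi(M)=\log|H_0(F,M)|-\log|H_1(F,M)|.$$
This is additive in short exact sequences.

\subsection{Systems}

\begin{definition}
A \emph{system} $\CV$ is a finite abelian group $V$ together with subgroups $D_s\le V$ and injective homomorphisms $\tau_s:D_s\to V$ for $s\in S$. It \emph{presents} the cokernel $M(\CV)$ of the map
\begin{equation}\label{eq:pres}
\bigoplus_s\Z[F]\otimes D_s\to\Z[F]\otimes V,\qquad g\otimes d\mapsto gs\otimes d-g\otimes\tau_sd.
\end{equation}
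A subgroup $U\le V$ is \emph{invariant} if $d\in U\iff\tau_sd\in U$ for all $s$ and all $d\in D_s$. It then defines a subsystem $\CU$ and a quotient system $\CV/\CU$.
\end{definition}

\begin{lemma}\label{lem:systems}
\begin{enumerate}[(i)]
\item The map \eqref{eq:pres} is injective and $V$ embeds in $M(\CV)$, so we may write $sd$ for $\tau_sd$. Moreover $\chi(M(\CV))=\log|V|-\sum_s\log|D_s|$.
\item Let $V_0$ be a finite subgroup generating a module $M$. Let $\Omega\subset F$ be finite, connected in the graph with edges $\{g,sg\}$, and contain a large enough ball around $1$. Then $V=\sum_{g\in\Omega}gV_0$ and $D_s=V\cap s^{-1}V$ present $M$. In particular, the $D_s$ can be made to contain any given finite subset of $M$.
\item If $U$ is invariant, then $0\to M(\CU)\to M(\CV)\to M(\CV/\CU)\to0$ is exact. Finitely generated submodules of modules are modules.
\item If $M(\CV)\to M'$ is a surjection of modules which is injective on $V$, then $\chi(M')\le\chi(M(\CV))$, with equality only for an isomorphism.
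\end{enumerate}
\end{lemma}

\begin{proof}
(i) A nonzero element of the source of \eqref{eq:pres} is supported on a finite set of edges $\{g,gs\}$ of a tree. This set has at least two leaves, and the image is nonzero at each of them. This proves both injectivity statements. Taking homology gives an exact sequence $0\to H_1\to\bigoplus_sD_s\to V\to H_0\to0$, whence the formula.

(ii) The module $M$ is the quotient of $\Z[F]\otimes V_0$ by finitely many relations, which we may assume are supported in $\Omega$. Induction along a path in $\Omega$ shows that $g\otimes v=1\otimes gv$ in $M(\CV)$ for $g\in\Omega$ and $v\in V_0$. So $V_0$ generates $M(\CV)$ and satisfies the relations of $M$. This gives an inverse to the natural map $M(\CV)\to M$.

(iii) Exactness follows from (i) and the snake lemma. Given a finitely generated submodule $L\subset M$, choose $V$ to contain its generators. Then $U=L\cap V$ is invariant and $L=M(\CU)$.

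(iv) Regard $V$ as a subgroup of $M'$ and consider two moves. The first enlarges every $D_s$ to $V\cap s^{-1}V$. It lowers $\chi$ unless it changes nothing. The second applies when $D_s=V\cap s^{-1}V$, and replaces $(V,D_s)$ by $(V+sV,V)$ or by $(V+s^{-1}V,s^{-1}V)$. It does not change the module presented, because the new group is the amalgam of two copies of $V$ along $D_s$, and the new relations eliminate the second copy. By (ii), finitely many moves lead to a system presenting $M'$.
\end{proof}

\subsection{Balanced modules}

For a module $M$ put $\beta(M)=\max_L\chi(M/L)$, over finitely generated submodules $L$, and call $L$ \emph{critical} if it attains the maximum. Let $\CV$ present $M$, and apply Lemma \ref{lem:systems}(iv) to $M(\CV/\CU)\to M/L$ with $U=L\cap V$. We find that the maximum exists, and that every critical submodule is $M(\CU)$ for an invariant $U$. In particular there are finitely many.

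We call $M$ \emph{balanced} if $\chi(M)=\beta(M)=0$. Then its quotient modules have $\chi\le0$, its finitely generated submodules have $\chi\ge0$, and its balanced submodules are the critical ones. The image of a map between balanced modules is both a quotient and a submodule, so it has $\chi=0$. It follows that kernels, images and cokernels of such maps are balanced. Extensions of balanced modules are clearly balanced.

Thus the balanced modules form an abelian category in which each object has finitely many subobjects. The words \emph{simple}, \emph{length} and \emph{composition factor} always refer to this category. Its Hom groups are finite, since a map is determined by its graph. A simple module $T$ is killed by a prime, and $K_T=\End(T)$ is a finite field, whose order we denote by $q_T$.

Let $R=\F_p[F]$. By the theorem of Cohn and Lewin \cite{Cohn,Lewin}, submodules of free $R$-modules are free, of well-defined rank. So the quotients of $M_A$ come from factorizations $A=BC$, and for $A$ of size $d\times e$ we have $\beta(M_A)=(e-\rho(A))\log p$. A full matrix is injective on row vectors, because its row module is free of the same rank as the source. Hence the balanced $R$-modules are exactly the $M_A$ with $A$ full; these are Cohn's torsion modules. Their composition series correspond to factorizations of $A$ into irreducible matrices.

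In accordance with Definition \ref{def:aperiodic}, a module is \emph{aperiodic} if it is balanced and shares no composition factor with any $\F_p[F/\langle w\rangle]=M_{w-1}$, $w\ne1$.

Suppose that $A$ is a square matrix over $\Z[F]$ which is full modulo each $p\in P$. Then $A$ is injective on $(\Z[F]\otimes G)^d$ for every $P$-group $G$, by induction on $|G|$. Therefore $G\mapsto M_A\otimes G$ is exact on $P$-groups. In particular $M_A\otimes G$ is balanced, and its composition factors are among those of the $M_A\otimes\F_p$. Let $p\in P$, and let $N$ be any $\Z[F]$-module killed by a power of $p$. Tensor the presentation of $M_A$ with $N$, and identify the coinvariants of $\Z[F]\otimes N$ with $N$ by $g\otimes m\mapsto g^{-1}m$. This gives an isomorphism, natural in $N$,
\begin{equation}\label{eq:dual}
H_1(F,M_A\otimes N)\simeq\ker(A^*:N^d\to N^d)=\Hom_F(M_{A^*},N).
\end{equation}
By Yoneda's lemma, a simple module $T=M_A$ therefore has a well-defined \emph{dual} $T^*=M_{A^*}$. Since the adjoint reverses factorizations, $T^*$ is simple, and it is aperiodic if $T$ is. Applying \eqref{eq:dual} to $T\otimes T^*$ in both orders shows that $q_{T^*}=q_T$.

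\subsection{Solutions}

Let $\CV$ present $M$. Throughout the paper we write $\Gamma=\widehat V$ and $B_s=\widehat{D_s}$, and define surjections $\pi_s,\pi'_s:\Gamma\to B_s$ by
$$(\pi_sx)(d)=x(d),\qquad(\pi'_sx)(d)=x(sd).$$
A subgroup $U$ is invariant if and only if $W=U^\perp$ satisfies $\pi_sW=\pi'_sW$ for all $s$. In that case we also call $W$ invariant, and we call it critical if $M(\CU)$ is critical. The quotient $M(\CV/\CU)$ has the data $(W,\pi_sW)$ in place of $(\Gamma,B_s)$, and the submodule $M(\CU)$ has the data $(\Gamma/W,B_s/\pi_sW)$.

Put $\Sol(M)=\Hom_F(M,\T^n)$. Its elements, the \emph{solutions}, are the same as the vectors $x\in\Gamma^n$ with
\begin{equation}\label{eq:sol}
\pi'_sx_{\sigma_s(i)}=\pi_sx_i\qquad(s\in S,\ i\in[n]).
\end{equation}
Let $\Sol_0(M)$ be the subgroup where $\sum_ix_i=0$. Both functors are left exact. The constant solutions form the dual group of $H_0(F,M)$, and $\sum_ix_i$ is always a constant solution. So if $n$ is prime to $|H_0(F,M)|$, then every solution is uniquely the sum of a constant solution and an element of $\Sol_0(M)$.

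For balanced modules $|H_0|=|H_1|$. Also $H_0$ is right exact and $H_1$ is left exact. Hence the condition that $n$ be prime to $|H_0|$ passes to balanced subquotients and extensions. For the modules $M_{A_j}\otimes G$ it holds whenever $n$ is allowed. Finally, Smith normal form gives, for square $A$,
\begin{equation}\label{eq:coksol}
\Sol_0(M_A\otimes\Z/a\Z)\simeq\cok(A^\circ(\sigma))\otimes\Z/a\Z,\qquad|\Sol_0(M_A\otimes G)|=\#\Hom(\cok(A^\circ(\sigma)),G).
\end{equation}

\section{An entropy inequality and its extremizers}\label{sec:entropy}

Fix a system presenting a module $M$. We write $H$ for Shannon entropy.

\begin{definition}
A \emph{stationary pair} consists of a $\Gamma$-valued random variable $X$, a finitely valued random variable $Y$, and functions $Y_s,Y_s'$ of $Y$ such that $(\pi_sX,Y_s)$ and $(\pi'_sX,Y'_s)$ have the same law for each $s$. We put
$$\Psi(X|Y)=H(X|Y)-\sum_sH(\pi_sX|Y_s).$$
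If $Y$ is constant, we call the law $\nu$ of $X$ stationary and write $\Psi(\nu)$ or $\Psi(X)$.
\end{definition}

\begin{proposition}\label{prop:entropy}
Every stationary pair satisfies $\Psi(X|Y)\le\beta(M)$.
\end{proposition}

\begin{proof}
We first show that every subgroup $W\le\Gamma$ satisfies
\begin{equation}\label{eq:psi}
\psi(W):=\log|W|-\sum_s\log|\pi_sW+\pi'_sW|\le\beta(M).
\end{equation}
Take $W$ minimal among the maximizers of $\psi$. Put $E_s=\pi_sW\cap\pi'_sW$, and let $W'$ consist of the $x\in W$ with $\pi_sx,\pi'_sx\in E_s$ for all $s$. Then
$$[W:W']\le\prod_s[\pi_sW:E_s][\pi'_sW:E_s]=\prod_s[\pi_sW+\pi'_sW:E_s],$$
so $\psi(W')\ge\psi(W)$. Thus $W'=W$, which means that $W$ is invariant. Then $\psi(W)$ is the value of $\chi$ on a quotient of $M$, and \eqref{eq:psi} follows.

Given a stationary pair, take two independent copies and form
$$(X^+,Y^+)=\big(X_1+X_2,\ (Y_1,Y_2)\big),\qquad(X^-,Y^-)=\big(X_1,\ (Y_1,Y_2,X_1+X_2)\big).$$
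These are stationary pairs, with $Y_s^+=(Y_{1,s},Y_{2,s})$ and $Y_s^-=(Y_{1,s},Y_{2,s},\pi_s(X_1+X_2))$, and likewise with primes. By the chain rule, both $H(X|Y)$ and $\Psi(X|Y)$ are the averages of their values on the two new pairs. Put $\Delta=H(X^+|Y^+)-H(X|Y)$.

\emph{Claim: for every $\epsilon>0$ there is $\eta>0$ such that $\Delta\le\eta$ implies $\Psi(X|Y)\le\beta(M)+\epsilon$.}

Suppose that a sequence of pairs with $\Delta\to0$ violates this. Let $\mu_Y$ be the conditional law of $X$ given $Y$. Then $\Delta=\E\,d(\mu_{Y_1},\mu_{Y_2})$, where
$$d(\mu,\mu')=H(\mu*\mu')-\tfrac12H(\mu)-\tfrac12H(\mu')$$
is continuous and nonnegative. If $d(\mu,\mu')=0$, then by strict concavity each of $\mu,\mu'$ is invariant under the differences of the support of the other. So both are uniform on cosets of the same subgroup.

Pass to a subsequence along which the law of $\mu_Y$ converges weakly. The function $d$ vanishes on the square of the support of the limit. Hence there is one subgroup $W$ such that the limit is supported on uniform laws on cosets of $W$. It follows that $H(X|Y)\to\log|W|$, and that translating $X$ by an element of $W$ changes the law of $(X,Y)$ by $o(1)$ in total variation. By stationarity, the law of $(\pi_sX,Y_s)$ is then asymptotically invariant under both $\pi_sW$ and $\pi'_sW$, hence under their sum. Uniform continuity of entropy gives $\liminf H(\pi_sX|Y_s)\ge\log|\pi_sW+\pi'_sW|$. So $\limsup\Psi\le\psi(W)\le\beta(M)$, which proves the claim.

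Now start from any pair and apply the two operations repeatedly, with independent uniform signs. The conditional entropies form a bounded martingale with increments $\pm\Delta_m$, so $\Delta_m\to0$ in probability. The values $\Psi_m$ also form a bounded martingale. By the claim, $\Psi_0=\lim\E\Psi_m\le\beta(M)+\epsilon$ for every $\epsilon>0$.
\end{proof}

For a real function $z$ on $\Gamma$ and $v\in V$, put
$$\tilde z(v)=\sum_xz(x)\big(\cos2\pi x(v)+\sin2\pi x(v)\big).$$
These Hartley coordinates satisfy $\sum_v\tilde z(v)^2=|\Gamma|\sum_xz(x)^2$. For pushforwards we have $\widetilde{\pi_sz}(d)=\tilde z(d)$ and $\widetilde{\pi'_sz}(d)=\tilde z(sd)$. The \emph{graph of $\CV$} has vertex set $V\setminus\{0\}$, and an edge from $d$ to $sd$ for each $s$ and each nonzero $d\in D_s$. A law $\nu$ is stationary if and only if $\tilde\nu$ is constant on the components of this graph.

\begin{lemma}\label{lem:forest}
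If $M$ is aperiodic, then the graph of $\CV$ is a forest. Moreover, there is $c>0$ such that $\Psi(\nu)\le-c\|\nu-u\|^2$ for all stationary $\nu$ near the uniform law $u$ on $\Gamma$.
\end{lemma}

\begin{proof}
A cycle gives a nontrivial reduced word $w$ and a nonzero $v\in M$ with $wv=v$. Some multiple of $v$ has prime order $p$, so there is a nonzero map $\F_p[F/\langle w\rangle]\to M$. This contradicts aperiodicity. Taylor expansion at $u$, with $\chi(M)=0$, gives
$$\Psi(\nu)=-\frac12\sum_{v\ne0}\tilde\nu(v)^2+\frac12\sum_s\sum_{0\ne d\in D_s}\tilde\nu(d)^2+O(\|\nu-u\|^3).$$
Each tree has one more vertex than it has edges, so the quadratic part is negative definite on stationary laws.
\end{proof}

We will use the following hypothesis, which holds for all aperiodic modules:
\begin{equation}\tag{$\dagger$}\label{eq:dagger}
\beta(M)=0,\text{ and every balanced quotient of $M$ is aperiodic.}
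\end{equation}

\begin{proposition}\label{prop:rigid}
Assume \eqref{eq:dagger}. A stationary law $\nu$ with $\Psi(\nu)=0$ is uniform on a coset of a critical subgroup.
\end{proposition}

\begin{proof}
Let $X_1,X_2$ be independent and stationary with $\Psi=0$. The chain rule gives
$$0=\Psi(X_1+X_2)+\Psi(X_1|X_1+X_2),$$
and both terms are at most $0$ by Proposition \ref{prop:entropy}. So the zeros of $\Psi$ are closed under convolution, and clearly also under negation. Hence the law $\nu_k$ with Fourier transform $|\hat\nu|^{2k}$ is a zero for every $k\ge1$.

Let $W$ be generated by the differences of the support of $\nu$. It is invariant by stationarity, and $\nu_k$ converges to the uniform law on $W$. By continuity $W$ is critical, so it corresponds to an aperiodic quotient of $M$. Lemma \ref{lem:forest} for that quotient shows that $\nu_k$ is exactly uniform on $W$ for large $k$. Thus $\hat\nu$ vanishes outside $W^\perp$, and $\nu$ is uniform on a coset of $W$.
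\end{proof}

\section{Counting solutions for Theorem \ref{thm:main}}\label{sec:count}

\subsection{Set-up}

Let $M$ be balanced. A solution is \emph{faithful} if it kills no nonzero balanced submodule. Equivalently, its entries do not all lie in one proper critical subgroup of $\Gamma$. Let $I(M)$ be the number of faithful elements of $\Sol_0(M)$. The kernel of a solution contains a unique maximal balanced submodule, so
\begin{equation}\label{eq:sumI}
|\Sol_0(M)|=\sum_NI(N),
\end{equation}
where $N$ runs over the balanced quotients of $M$.

Let $\mathcal{C}(M)$ be the group of locally constant functions from the profinite group $\widehat M$ to $\T$ which vanish at $0$. The group $F$ acts on it, and it contains $M$ as the subgroup of additive functions. Put $\Theta(M)=H_1(F,\mathcal C(M))$. For a system $\CV$ presenting $M$, let $\Theta(\CV)\subset\Theta(M)$ consist of the tuples $(\theta_s)$ in which $\theta_s$ factors through $B_s$. Explicitly, these are the functions $\theta_s:B_s\to\T$ with $\theta_s(0)=0$ and
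\begin{equation}\label{eq:theta}
\sum_s\theta_s(\pi_sx)=\sum_s\theta_s(\pi'_sx)\qquad\text{for all }x\in\Gamma.
\end{equation}

\begin{theorem}[Asymptotic moments]\label{thm:moments}
Let $M$ be aperiodic. Then $\Theta(M)$ is finite, and equals $\Theta(\CV)$ for every system presenting $M$. As $n\to\infty$ through integers prime to $|H_0(F,M)|$,
$$\E[I(M)]\longrightarrow\kappa(M):=\frac{|\Theta(M)|}{|H_1(F,M)|}.$$
The same holds conditionally on the signs of the $\sigma_s$.
\end{theorem}

Let $x\in\Gamma^n$ have empirical law $\nu$, and put $\bn=n\nu$. By \eqref{eq:sol}, $x$ can be a solution only if $\nu$ is stationary, and then it is one with probability $\prod_s\binom{n}{\pi_s\bn}^{-1}$. So the expected number of solutions with stationary empirical law $\nu$ is
\begin{equation}\label{eq:type}
\binom{n}{\bn}\prod_s\binom{n}{\pi_s\bn}^{-1}\le(n+1)^{\sum_s|B_s|}e^{n\Psi(\nu)}.
\end{equation}
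There are polynomially many empirical laws. Under \eqref{eq:dagger}, Propositions \ref{prop:entropy} and \ref{prop:rigid} and compactness therefore give the following for each $\delta>0$. \emph{The expected number of solutions whose empirical law is not within $\delta$, in total variation, of a stationary uniform law on a coset of a critical subgroup is exponentially small.} The next two propositions treat the remaining solutions.

\begin{proposition}\label{prop:sparse}
Let $N$ satisfy \eqref{eq:dagger}, fix a system presenting it, and let $N'$ be any module. Let $L_\delta$ be the number of solutions for $N$ that have between $1$ and $\delta n$ nonzero entries. If $\delta$ is small enough, then $\E[L_\delta\cdot|\Sol(N')|]=o(\E|\Sol(N')|)$.
\end{proposition}

\begin{proposition}\label{prop:laplace}
Let $M$ be aperiodic. If $\delta$ is small enough, then the expected number of solutions whose empirical law is within $\delta$ of the uniform law on $\Gamma$ converges to $|\Theta(\CV)|<\infty$.
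\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:moments}, assuming Propositions \ref{prop:sparse} and \ref{prop:laplace}]
We prove by induction on the length that $\E|\Sol(M)|=O(1)$, and evaluate $\E[I(M)]$ along the way. Fix a system and a small $\delta<1/2$.

Consider the solutions close to a stationary uniform law on a coset $c+W$, where $W=U^\perp\ne\Gamma$ is critical. Put $N=M(\CU)\ne0$. The image $\bar c$ of $c$ in $\Gamma/W$ is a constant solution for $N$. So $\bar x-\bar c$ is a solution for $N$ with at most $\delta n$ nonzero entries, and $\bar x$ has at most $|\Sol(M/N)|$ lifts. By Proposition \ref{prop:sparse} and induction, the solutions with $\bar x\ne\bar c$ have expected number $o(1)$, and those with $\bar x=\bar c$ have expected number $O(1)$. If one of the latter has sum zero, then $n\bar c=0$. Since $n$ is prime to $|H_0(F,N)|$, this gives $\bar c=0$, and the solution is not faithful.

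The solutions close to the uniform law on $\Gamma$ are all faithful. Their set is preserved by adding constant solutions, so the proportion of them with sum zero is exactly $1/|H_0(F,M)|=1/|H_1(F,M)|$. Proposition \ref{prop:laplace} now completes the induction and gives $\E[I(M)]\to|\Theta(\CV)|/|H_1(F,M)|$.

In particular $|\Theta(\CV)|$ does not depend on the system. Every finite subset of $\Theta(M)$ lies in some $\Theta(\CV)$, by Lemma \ref{lem:systems}(ii), so $\Theta(\CV)=\Theta(M)$.

Finally, for fixed $x$, the permutations $\sigma_s$ satisfying \eqref{eq:sol} form either the empty set or a coset of a Young subgroup. If $n>|B_s|$, this subgroup contains a transposition. So conditioning on the signs does not change the probability that $x$ is a solution.
\end{proof}

\subsection{Sparse solutions}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Define the \emph{degree} of $y\in\Gamma$ to be the number of nonzero elements among the $2|S|$ projections $\pi_sy,\pi'_sy$. No nonzero $y$ has degree $0$, since it would generate an invariant subgroup with $\chi>0$.

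We may assume that no $y$ has degree $1$ either. Indeed, suppose that only $\pi_sy$ is nonzero; the case of $\pi'_sy$ is symmetric. Then $V_0=\ker y$ contains $tD_t$ for all $t$, and $D_t$ for $t\ne s$. Also $V=V_0+D_s$, since otherwise some nonzero character would have degree $0$. Replacing $(V,D_s)$ by $(V_0,D_s\cap V_0)$ does not change the module, because the relation $1\otimes d=s^{-1}\otimes sd$ eliminates the missing generators. This replacement does not increase the number of nonzero entries of a solution, and it can be made only finitely many times.

Let $x$ be a solution with $m\ge1$ nonzero entries, and let $m_s=\#\{i:\pi_sx_i\ne0\}$. Form a graph on the support of $x$, with an edge from $i$ to $\sigma_s(i)$ whenever $\pi_sx_i\ne0$. It has $\sum_sm_s$ edges, and the degree of the vertex $i$ is the degree of $x_i$.

Suppose that a nonbacktracking walk passes through more than $2|S||\Gamma|$ consecutive vertices of degree $2$. Then some pair consisting of a label $x_i$ and an outgoing letter is repeated. Closing up the walk between the two occurrences gives a labeled cycle which spells a cyclically reduced word $w\ne1$. This cycle embeds in the Schreier graph of $F/\langle w\rangle$. Extending the labels by zero gives a finitely supported solution of \eqref{eq:sol} on that graph, hence a nonzero map $N\to(\Z/a\Z)[F/\langle w\rangle]$ for some $a$. The target is balanced and $\beta(N)=0$, so the image is a balanced quotient of $N$ which is not aperiodic. This contradicts \eqref{eq:dagger}.

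Thus every vertex is within bounded distance of a vertex of degree at least $3$. It follows that $\sum_sm_s\ge(1+c)m$ for a constant $c>0$. So a given $x\in\Gamma^n$ with $m$ nonzero entries is a solution with probability at most
$$\prod_s\binom{n}{m_s}^{-1}\le(m/n)^{(1+c)m}.$$

The event that $x$ is a solution depends only on the values of each $\sigma_s$ at $m_s\le m$ fixed points. A uniform permutation conditioned on $m_s$ values is obtained from an unconditioned one by composing with at most $m_s$ transpositions, correcting one value at a time. A transposition changes two of the equations \eqref{eq:sol} for $N'$, so it changes $|\Sol(N')|$ by a bounded factor. Therefore $\E[\,|\Sol(N')|\mid x\text{ is a solution}]\le C^m\E|\Sol(N')|$. Summing over $x$ gives
$$\frac{\E[L_\delta\cdot|\Sol(N')|]}{\E|\Sol(N')|}\le\sum_{1\le m\le\delta n}\big(eC|\Gamma|(m/n)^c\big)^m.$$
For small $\delta$ this tends to $0$ by dominated convergence.
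\end{proof}

\subsection{Equidistributed solutions}

\begin{proof}[Proof of Proposition \ref{prop:laplace}]
For $G=\Gamma$ or $G=B_s$, let $\R_0^G\supset\Z_0^G$ be the real and integer functions on $G$ with sum zero. Define
$$\partial:\R^\Gamma_0\to\bigoplus_s\R^{B_s}_0,\qquad\partial z=(\pi_sz-\pi'_sz)_s.$$
In Hartley coordinates, $\partial$ is the coboundary map of the graph of $\CV$, which is a forest. So $\partial$ is surjective, and its kernel has dimension equal to the number of trees,
$$t=(|\Gamma|-1)-\sum_s(|B_s|-1).$$
The cokernel $Q$ of $\partial:\Z_0^\Gamma\to\bigoplus_s\Z_0^{B_s}$ is therefore finite. Its character group is $\Theta(\CV)$, by \eqref{eq:theta}.

Give each $\R_0^G$ the Lebesgue measure for which $\Z_0^G$ has covolume one. Let $\phi_G$ be the density of the Gaussian vector whose Hartley coordinates at $v\ne0$ are independent standard normal variables. Put $z=(\bn-nu)/\sqrt n$, and recall that $|\Gamma|=\prod_s|B_s|$. By Stirling's formula, for bounded $z$ the left side of \eqref{eq:type} is
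$$(1+o(1))\,n^{-t/2}\,\frac{\phi_\Gamma(z)}{\prod_s\phi_{B_s}(\pi_sz)}.$$
Throughout the $\delta$-neighborhood it is $O(n^{-t/2}e^{n\Psi(\nu)})=O(n^{-t/2}e^{-c\|z\|^2})$, by Stirling's formula and Lemma \ref{lem:forest}.

The integer vectors $\bn$ with sum $n$ and $\pi_s\bn=\pi'_s\bn$ for all $s$ form a translate of the lattice $\ker\partial\cap\Z_0^\Gamma$. This set is not empty, since it contains $n$ times the point mass at $0$. So our expectation is a dominated Riemann sum. It converges to the integral of $\phi_\Gamma/\prod_s\phi_{B_s}$ over $\ker\partial$, for the measure which gives this lattice covolume one.

The Lebesgue measures on the source and target of $\partial$ induce a measure $\mu$ on $\ker\partial$. Since $\partial\Z_0^\Gamma$ has covolume $|Q|$, the limit is
$$|Q|\int_{\ker\partial}\frac{\phi_\Gamma(z)}{\prod_s\phi_{B_s}(\pi_sz)}\,d\mu(z).$$
This integral is unchanged if we rescale the Lebesgue measures, and rescale the probability densities $\phi_G$ accordingly. We may thus compute it in Hartley coordinates. On each tree, the change of variables to the value at a root and the differences along edges is unimodular. A tree with $e$ edges therefore contributes $\int_\R\phi(y)^{e+1}\phi(y)^{-e}\,dy=1$, where $\phi$ is the standard normal density. So the limit is $|Q|=|\Theta(\CV)|$.
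\end{proof}

\section{The limiting moments and the four symmetry classes}\label{sec:cycles}

All modules in this section are aperiodic. Let $\Mult(M_1,\ldots,M_k)$ be the group of locally constant multiadditive maps $\widehat M_1\times\cdots\times\widehat M_k\to\T$, and put
$$\CB(M_1,\ldots,M_k)=H_1(F,\Mult(M_1,\ldots,M_k)).$$
Both functors are left exact in each variable. If all the $M_i$ are free over $\Z/a\Z$, then $\Mult$ is their tensor product. If $T$ is simple and killed by $p$, then $\Mult(T,M)=T\otimes M[p]$, where $M[p]$ is the kernel of $p$. So \eqref{eq:dual} gives
\begin{equation}\label{eq:bil}
\CB(T,M)\simeq\Hom_F(T^*,M).
\end{equation}

\begin{lemma}\label{lem:cubic}
If $k\ge3$, then $\CB(M_1,\ldots,M_k)=0$.
\end{lemma}

\begin{proof}
By left exactness we may assume that the modules are simple, say $T_1,\ldots,T_k$, and killed by the same prime. By \eqref{eq:dual} we must show that every map $\varphi:T_1^*\to T_2\otimes\cdots\otimes T_k$ is zero.

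Choose a system $(V^1,D^1_s)$ presenting $T_1^*$. Then choose systems presenting the other $T_i$ which are so large that $\varphi(V^1)\subset\bigotimes_{i\ge2}V^i$ and $\varphi(D^1_s)\subset\bigotimes_{i\ge2}D^i_s$. Let $X_2,\ldots,X_k$ be independent uniform linear functionals on $V^2,\ldots,V^k$, and put $X_1=(X_2\otimes\cdots\otimes X_k)\circ\varphi$.

Then $\pi_sX_1$ is a function of $(\pi_sX_i)_{i\ge2}$. Since $\varphi$ is equivariant, $\pi'_sX_1$ is the same function of $(\pi'_sX_i)_{i\ge2}$. Hence $(X_1,\ldots,X_k)$ is stationary for the direct sum of the systems, and
$$\Psi(X_1,\ldots,X_k)=\sum_{i\ge2}\chi(T_i)=0.$$
By Proposition \ref{prop:rigid} its support is a coset. This coset contains $0$, so $X_1$ is an additive function of $(X_2,\ldots,X_k)$. But $X_1$ vanishes whenever one of these $k-1\ge2$ arguments does. So $X_1=0$, and $\varphi=0$.
\end{proof}

The \emph{polarization} of $\theta=(\theta_s)\in\Theta(M)$ is the tuple of functions $\theta_s(y+z)-\theta_s(y)-\theta_s(z)$.

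\begin{proposition}\label{prop:quadratic}
Polarization embeds $\Theta(M)/H_1(F,M)$ in the symmetric part of $\CB(M,M)$. Moreover,
\begin{equation}\label{eq:kappasum}
\kappa(M\oplus M')=\kappa(M)\,\kappa(M')\,|\CB(M,M')|.
\end{equation}
In particular, $\kappa(M)=1$ if there are no composition factors $T,T'$ of $M$ with $T'\simeq T^*$.
\end{proposition}

\begin{proof}
We show that the components of every $\theta\in\Theta(M)=\Theta(\CV)$ have degree at most two, meaning that their third differences vanish. We may assume that $\theta$ has prime power order $\ell^j$, so that its values lie in a copy of $\Z/\ell^j\Z$. Write $V=V_\ell\oplus V'$, where $V_\ell$ is the $\ell$-part.

Embed $\Z/\ell^j\Z$ in $\Z_\ell[\zeta]/\ell^j$, where $\zeta$ is a root of unity of order $|V'|$. Over this ring we can expand $\theta_s$ in the characters of the prime-to-$\ell$ part of $B_s$. The coefficients $c_{s,d}$ are indexed by $d\in D_s\cap V'$, and are functions on the $\ell$-part of $B_s$. The pairs $(s,d)$ with $d\ne0$ and $c_{s,d}\ne0$ are the edges of a subforest of the graph of $\CV$. If this subforest had a leaf $v$, then the coefficient of $v$ in \eqref{eq:theta} would have exactly one nonzero term, which is impossible. So each $\theta_s$ factors through an $\ell$-group.

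The augmentation ideal of the group ring of an $\ell$-group over $\Z/\ell^j\Z$ is nilpotent, so each $\theta_s$ has finite degree. If $k$ is the largest of these degrees, then the $k$-fold differences of the $\theta_s$ form a nonzero element of $\CB(M,\ldots,M)$. Lemma \ref{lem:cubic} gives $k\le2$.

It follows that the polarization is biadditive. It vanishes exactly when $\theta$ is additive, which proves the first statement. For a direct sum, sending $\theta$ to its two restrictions and its cross term gives
$$\Theta(M\oplus M')\simeq\Theta(M)\oplus\Theta(M')\oplus\CB(M,M'),$$
and hence \eqref{eq:kappasum}. The last statement follows from \eqref{eq:bil} and left exactness.
\end{proof}

Let $T\simeq T^*$ be simple, and write $K=K_T$ and $q=q_T$. By \eqref{eq:bil}, $\CB(T,T)$ is a line over $K$, acting on the second variable. The action on the first variable commutes with this one. So there is an automorphism $\iota$ of $K$ with $\omega_s(cy,z)=\omega_s(y,\iota(c)z)$ for all $\omega\in\CB(T,T)$. Transposition $\omega\mapsto\omega^t$ is an $\iota$-semilinear involution, so $\iota^2=1$.

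The polarizations form a group of $\kappa(T)$ symmetric elements. This group is stable under multiplication by $c\,\iota(c)$, and it contains every $\omega+\omega^t$, the polarization of $y\mapsto\omega(y,y)$. If $\iota\ne1$, it therefore consists of all $\sqrt q$ symmetric elements. If $\iota=1$, it is a $K$-subspace, because the squares span $K$ additively.

\begin{definition}
A self-dual simple module $T$ has \emph{symmetric}, \emph{Hermitian} or \emph{alternating type} according as $\kappa(T)$ equals $1$, $\sqrt q$ or $q$.
\end{definition}

By \eqref{eq:bil} and \eqref{eq:kappasum} we have $\kappa(T^k)=\kappa(T)^kq^{k(k-1)/2}$. So in the three cases,
\begin{equation}\label{eq:types}
\kappa(T^k)=q^{k(k-1)/2},\qquad q^{k^2/2},\qquad q^{k(k+1)/2}.
\end{equation}
For any simple $T$ put $r_T=\dim_{K_T}\Sol_0(T)$. In the alternating case, $r_T$ satisfies an exact constraint.

\begin{proposition}\label{prop:parity}
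Let $T$ have alternating type, and put $h=\dim_KH_0(F,T)$. There are integers $d_s$ such that, whenever $n$ is prime to $|H_0(F,T)|$,
$$r_T\equiv(n-1)h+\sum_sd_s\,(n-\cyc(\sigma_s))\pmod2,$$
where $\cyc$ denotes the number of cycles.
\end{proposition}

\begin{proof}
Choose $\theta\in\Theta(T)$ with nonzero polarization $\omega$. Identify $\widehat T$ with $\Hom_K(T,K)$ by means of $\frac1p\tr$, where $\tr:K\to\F_p$ is the trace. Since $\iota=1$, we have $\omega_s=\frac1p\tr b_s$ for symmetric $K$-bilinear forms $b_s$, which again satisfy $\sum_s(s-1)b_s=0$. Let $D_s\subset T$ be the annihilator of the radical of $b_s$, let $d_s=\dim_KD_s$, and let $V=\sum_s(D_s+sD_s)\ne0$.

For this system $\CV$, the form $b_s$ is nondegenerate on $B_s$. The map $x\mapsto(\pi_sx,\pi'_sx)_s$ embeds $\Gamma$ in $\bigoplus_sB_s^2$, and its image is totally isotropic for $\bigoplus_s(b_s\oplus-b_s)$. Therefore $\chi(M(\CV))\le0$. The image of $M(\CV)$ in $T$ has $\chi\ge0$. By Lemma \ref{lem:systems}(iv), $\CV$ presents a nonzero balanced submodule of $T$, which must be $T$. It follows that $\Gamma$ is Lagrangian, and by Theorem \ref{thm:moments} that $\theta\in\Theta(\CV)$.

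On $(\bigoplus_sB_s^2)^n$, with coordinates $y_{s,i}$ and $y'_{s,i}$, let $b$ be the sum of $n$ copies of the above form. Put
$$\vartheta=\sum_{s,i}\big(\theta_s(y_{s,i})-\theta_s(y'_{s,i})\big),$$
whose polarization is $\frac1p\tr b$. Consider three Lagrangians of dimension $N=n\sum_sd_s$:
$$L_0=\Gamma^n,\qquad L_1=\{y'_{s,i}=y_{s,i}\},\qquad L_2=\{y'_{s,\sigma_s(i)}=y_{s,i}\}.$$
The function $\vartheta$ vanishes on each of them. Write $L_{ij}$ and $L_{012}$ for their intersections, and $l_{ij}$ and $l_{012}$ for the dimensions of these.

We use the form attached to a triple of Lagrangians by Wall \cite{Wall}. The space of $x=(x_0,x_1,x_2)\in L_0\times L_1\times L_2$ with sum zero has dimension $N+l_{012}$, and carries the form $(x,x')\mapsto b(x_1,x_2')$. Since $\vartheta$ vanishes at $x_1$, $x_2$ and $x_1+x_2$, we have $\tr b(x_1,x_2)=0$. Replacing $x$ by $cx$ for $c\in K$ gives $b(x_1,x_2)=0$, so the form is alternating.

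As $x'$ varies, $x'_2$ ranges over $L_2\cap(L_0+L_1)$, whose orthogonal complement is $L_2+L_{01}$. So the radical is given by $x_1\in L_{01}+L_{12}$, and has dimension $l_{01}+l_{12}-l_{012}+l_{02}$. An alternating form has even rank, so
$$l_{02}\equiv l_{01}+(N-l_{12})\pmod2.$$
Finally, $l_{02}=\dim_K\Sol(T)=r_T+h$, while $l_{01}=nh$ and $N-l_{12}=\sum_sd_s(n-\cyc(\sigma_s))$.
\end{proof}

\section{Moment comparison and the proofs of Theorems \ref{thm:main} and \ref{thm:four}}\label{sec:comparison}

Let $J_k(r;q)=\prod_{j<k}(q^r-q^j)$, the number of injections $\F_q^k\to\F_q^r$. Let $r$ be the dimension of the kernel of a uniformly random matrix over $\F_q$ which is either $(N-u)\times N$, or $N\times N$ and symmetric, Hermitian or alternating. Counting the free entries in the first $k$ columns shows that, as $N\to\infty$, $\E J_k(r;q)$ converges respectively to
\begin{equation}\label{eq:classical}
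q^{uk},\qquad q^{k(k-1)/2},\qquad q^{k^2/2},\qquad q^{k(k+1)/2}.
\end{equation}
In the last case $r\equiv N\pmod2$.

\begin{lemma}\label{lem:determine}
For $1\le i\le m$, let $\mathfrak m_i(k)$ be one of the sequences \eqref{eq:classical} with $q=q_i$. Let $\mu_n$ be finite measures on $\Z_{\ge0}^m$ such that, for some $c>0$ and all $k_1,\ldots,k_m\ge0$,
$$\int\prod_iJ_{k_i}(r_i;q_i)\,d\mu_n\longrightarrow c\prod_i\mathfrak m_i(k_i).$$
For each $i$ of alternating kind, assume that the $\mu_n$ are supported on one fixed parity of $r_i$. Then $\mu_n$ converges in total variation to $c\prod_i\lambda_i$. Here $\lambda_i$ is the limiting law of $r$ in the corresponding matrix ensemble, with $N$ of that parity in the alternating case.
\end{lemma}

\begin{proof}
We have $q^{kr}=\sum_l\binom kl_qJ_l(r;q)$ and $\binom kl_q\le4q^{l(k-l)}$. So the integrals of $\prod_iq_i^{k_ir_i}$ converge to $c\prod_ib_i(k_i)$, where $b_i(k)=O(q_i^{k(k+1)/2})$ in the alternating case and $b_i(k)=O(q_i^{k^2/2})$ otherwise. In particular the $\mu_n$ are tight, and every subsequential limit $\mu$ has these moments.

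Fix a possible value $(j_1,\ldots,j_m)$, and let $g_i(z)=\prod_r(1-zq_i^{-r})$, where $r$ runs over the possible values of $r_i$ other than $j_i$. The $k$-th Taylor coefficient of $g_i$ is $O(q_i^{-k(k-1)})$ in the alternating case, and $O(q_i^{-k(k+1)/2})$ otherwise. So in
$$\mu(\{(j_1,\ldots,j_m)\})\prod_ig_i(q_i^{j_i})=\int\prod_ig_i(q_i^{r_i})\,d\mu$$
we may integrate term by term, with absolute convergence. This determines $\mu$ as $c$ times a product measure, whose $i$-th factor depends only on $\mathfrak m_i$, $q_i$ and the parity. Applying this to the matrix ensembles themselves identifies the factors.
\end{proof}

Now let $M_1,\ldots,M_k$ be aperiodic modules. Choose a set $\CT$ of their composition factors which contains exactly one member of each class $\{T,T^*\}$ that occurs. For a balanced module $N$, put $a_T(N)=\dim_{K_T}\Hom_F(T,N)$. Fix the parity of $n$ and the signs of the $\sigma_s$, and define a law $\lambda_{T,N}$ as follows.
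\begin{itemize}
\item If $T\not\simeq T^*$, it is the rectangular law of Lemma \ref{lem:determine} with $q=q_T$ and $u=a_{T^*}(N)-a_T(N)$.
\item If $T\simeq T^*$, it is the symmetric, Hermitian or alternating law, according to the type of $T$. In the alternating case we take the parity of $r_T-a_T(N)$, which is fixed by Proposition \ref{prop:parity}.
\end{itemize}

\begin{theorem}\label{thm:modules}
Condition on the signs, and let $n\to\infty$ through integers of a fixed parity which are prime to all $|H_0(F,M_j)|$. Let $M$ be any balanced module whose composition factors occur in the $M_j$. Then for every $\br=(j_T)_{T\in\CT}$,
\begin{equation}\label{eq:limit}
\E\Big[|\Sol_0(M)|\cdot\mathbf 1\big((r_T)_{T\in\CT}=\br\big)\Big]\longrightarrow\sum_N\kappa(N)\prod_{T\in\CT}\lambda_{T,N}\big(j_T-a_T(N)\big),
\end{equation}
where $N$ runs over the balanced quotients of $M$. Moreover, the abelian groups $\Sol_0(M_1),\ldots,\Sol_0(M_k)$ converge jointly in distribution, and the limit is determined by \eqref{eq:limit}.
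\end{theorem}

\begin{proof}
Fix $N$, write $a_T=a_T(N)$, and let $N'=N\oplus\bigoplus_{T\in\CT}T^{k_T}$. An element of $\Sol_0(N')$ is faithful if and only if, for every simple $T$, the $K_T$-linear map $\Hom_F(T,N')\to\Sol_0(T)$ that it induces is injective. Counting the faithful extensions of each faithful element of $\Sol_0(N)$ gives
$$I(N')=I(N)\prod_{T\in\CT}q_T^{a_Tk_T}J_{k_T}(r_T-a_T;q_T),$$
where $r_T\ge a_T$ whenever $I(N)>0$. No two distinct members of $\CT$ are dual. So by \eqref{eq:bil} and \eqref{eq:kappasum},
$$\kappa(N')=\kappa(N)\prod_{T\in\CT}\kappa(T^{k_T})\,q_T^{a_{T^*}(N)k_T}.$$
Theorem \ref{thm:moments} now gives
$$\E\Big[I(N)\prod_TJ_{k_T}(r_T-a_T;q_T)\Big]\longrightarrow\kappa(N)\prod_T\kappa(T^{k_T})\,q_T^{(a_{T^*}(N)-a_T)k_T}.$$
If $T\not\simeq T^*$ then $\kappa(T^{k_T})=1$, and otherwise it is given by \eqref{eq:types}. So Lemma \ref{lem:determine} applies to the law of $(r_T-a_T)_T$ weighted by $I(N)$. Summing its conclusion over $N$, using \eqref{eq:sumI}, proves \eqref{eq:limit}. The case $M=0$ shows that $(r_T)_T$ converges in distribution.

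Write a simple module $T$ as $M_A$. Transposing $A(\sigma)$ and $A(1)$ shows that $r_{T^*}=r_T$. So by left exactness, the groups $\Sol_0(M_j)$ have bounded order on the event $(r_T)_T=\br$. On this event the tuple $(\Sol_0(M_j))_j$ thus ranges over a finite set of isomorphism classes.

Consider the functions $(H_j)_j\mapsto\prod_j\#\Hom(G_j,H_j)$, indexed by tuples of finite abelian groups $G_j$. They include the constant $1$, are closed under products, and separate points. So they span all functions on that finite set. Also
$$\prod_j\#\Hom(G_j,\Sol_0(M_j))=\Big|\Sol_0\Big(\bigoplus_jM_j\otimes G_j\Big)\Big|.$$
The module on the right is a direct sum of cokernels of integers acting on the $M_j$, so \eqref{eq:limit} applies to it. Hence the probability of each tuple, jointly with the event $(r_T)_T=\br$, converges. Since $(r_T)_T$ is tight, the theorem follows.
\end{proof}

For the converse in Theorem \ref{thm:main} we use two known results. Let $u\in F$ be nontrivial and not a proper power.
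\begin{itemize}
\item By \cite[Section 1.2]{EWPS}, the one-sided ideals of $\F_p[F]$ of rank one which contain $u^m-1$ are those generated by $\phi(u)$, for divisors $\phi$ of $t^m-1$ in $\F_p[t]$.
\item By \cite[Theorem 1.3]{HP}, the joint moments of the numbers of short cycles of $u(\sigma)$ have the same limits as for a uniform permutation. So the numbers of cycles of lengths $l=1,2,\ldots$ converge to independent Poisson variables with means $1/l$.
\end{itemize}
The first result shows that every simple module which is not aperiodic has the form $M_{\phi(u)}$, with $\phi$ a nonconstant divisor of some $t^m-1$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:four}]
Theorem \ref{thm:four} is the case $M=0$ of \eqref{eq:limit}, with $M_j=M_{A_j}$. If the $A_j$ in Theorem \ref{thm:main} are full and aperiodic modulo each $p\mid a$, then the modules $M_{A_j}\otimes\Z/a\Z$ are aperiodic. Convergence follows from Theorem \ref{thm:modules} and \eqref{eq:coksol}, after averaging over the signs.

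If $A_j$ is not full modulo $p$, then $A_j(\sigma)$ has corank at least $n$ over $\F_p$. If it is full but not aperiodic, then it has a factor similar to some $\phi(u)$ as above. The corank of a product of square matrices is at least that of each factor, and similar matrices have isomorphic kernels at $\sigma$. So the corank of $A_j(\sigma)$ is at least that of $\phi(u(\sigma))$. This in turn is at least the number of cycles of $u(\sigma)$ whose length is divisible by $m$. That number tends to infinity in probability, because $\sum_{m\mid l}1/l$ diverges. Passing to $A_j^\circ(\sigma)$ changes the corank by a bounded amount.
\end{proof}

\section{Explicit limit distributions and the proofs of Theorems \ref{thm:CL} and \ref{thm:prod}}\label{sec:explicit}

In this section $G$ and the $G_j$ are $P$-groups. We use the following consequence of \cite[Theorem 8.3 and Corollary 9.2]{W0} and \cite[Section 3]{W1}. If random finitely generated abelian groups $X_n$ satisfy $\E\#\Sur(X_n,G)\to1$ for all $G$, then $X_n[P]$ converges to the distribution \eqref{eq:CL}. If these moments converge instead to $|\wedge^2G|$, then $X_n[P]$ converges to the distribution in Theorem \ref{thm:CL}(b).

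\begin{lemma}\label{lem:subs}
If $A$ is absolutely irreducible modulo every $p\in P$, then the balanced submodules of $M_A\otimes G$ are exactly the $M_A\otimes H$ with $H\le G$.
\end{lemma}

\begin{proof}
A nonzero balanced submodule contains a simple one, which is killed by some $p$. By exactness, the kernel of $p$ on $M_A\otimes G$ is $M_A\otimes G[p]$, a direct sum of copies of the simple module $M_A\otimes\F_p$. Since the endomorphism field is $\F_p$, the simple submodule is $M_A\otimes C$ for a subgroup $C$ of order $p$. Now pass to $G/C$ and use induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CL}]
Write $M=M_A$. By \eqref{eq:coksol}, \eqref{eq:sumI}, Theorem \ref{thm:moments} and Lemma \ref{lem:subs},
$$\E\#\Hom(\cok(A^\circ(\sigma)),G)\longrightarrow\sum_{H\le G}\kappa(M\otimes G/H)=\sum_{H\le G}\kappa(M\otimes H).$$
By induction on $|G|$, it follows that $\E\#\Sur(\cok(A^\circ(\sigma)),G)\to\kappa(M\otimes G)$. In case (a) this equals $1$, by Proposition \ref{prop:quadratic}.

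In case (b), put $N_e=M\otimes\Z/p^e\Z$, which is flat and hence free over $\Z/p^e\Z$. By \eqref{eq:dual}, $\CB(N_e,N_e)\simeq\Hom_F(M,N_e)$. This group has at most $p^e$ elements by left exactness, so it is cyclic of order $p^e$, generated by the projection.

We claim that transposition acts on it by $-1$. Let $C_1\to C_0$ be the free resolution of $N_e$ over $(\Z/p^e\Z)[F]$ given by $A$, with bases $e'_i$ and $e_i$. Its tensor square is a free resolution of $N_e\otimes N_e$. The chain $\sum_i(e'_i\otimes e_i-e_i\otimes e'_i)$ has boundary
$$\sum_{i,j}(A_{ij}e_j\otimes e_i-e_i\otimes A_{ij}e_j),$$
which vanishes in the coinvariants because $A=A^*$. Mapping the second factor to $N_e$ shows that the class of this chain corresponds to the projection under \eqref{eq:dual}. Transposition negates the chain, which proves the claim.

As $p$ is odd, Proposition \ref{prop:quadratic} now gives $\kappa(N_e)=1$. For $f\ge e$ we have $\Mult(N_f,N_e)=\Mult(N_f[p^e],N_e)$ and $N_f[p^e]\simeq N_e$, so $|\CB(N_f,N_e)|=p^e$. Modules belonging to different primes have $\CB=0$. Decomposing $G$ into cyclic groups and using \eqref{eq:kappasum}, we obtain $\kappa(M\otimes G)=|\wedge^2G|$.
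\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Let $M_j=M_{f_1\cdots f_j}$. Right multiplication by $f_j$ embeds $M_{j-1}\otimes G$ in $M_j\otimes G$, with quotient $M_{f_j}\otimes G$.

Fix $p\in P$ and put $T_i=M_{f_i}\otimes\F_p$, with generator $m_i$. Let $F_i$ be the subgroup generated by the variables of $f_i$. The module $T_i$ is induced from $F_i$. So for $l\ne i$ it is free over the domain $\F_p[F_l]$, with a basis containing $m_i$. Thus $f_l$ and $f_l^*$ act injectively on $T_i$, and $T_i$ is isomorphic to neither $T_l$ nor $T_l^*$. Hence $\kappa=1$ for all modules considered below.

The kernel of $f_i$ on $T_i$ is $\End(T_i)m_i=\F_pm_i$. For $i<k$ we have $m_i\notin f_{i+1}T_i$, since $f_{i+1}$ is not a unit modulo $p$. It follows that $f_1\cdots f_j$ is injective on $T_i$ when $j>i$. In other words,
\begin{equation}\label{eq:uniserial}
\Hom_F(M_j,T_i)=0\qquad(i<j).
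\end{equation}

Let $N\subset M_k\otimes G$ be balanced, and put $N_j=N\cap(M_j\otimes G)$. By Lemma \ref{lem:subs}, the image of $N_j$ in $M_{f_j}\otimes G$ is $M_{f_j}\otimes H_j$ for some $H_j\le G$. The image of $M_j\otimes H_j$ in $(M_j\otimes G)/N_j$ lies in the image of $M_{j-1}\otimes G$. So its composition factors are among the $T_i$ with $i<j$, and it is zero by \eqref{eq:uniserial}. Therefore $H_1\ge\cdots\ge H_k$ and $N=\sum_jM_j\otimes H_j$. Conversely, each such chain gives a balanced submodule from which the chain is recovered in this way.

Take $G=G_1\oplus\cdots\oplus G_k$. The submodule $\bigoplus_jM_j\otimes G_j$ corresponds to the chain $G_{\ge j}=G_j\oplus\cdots\oplus G_k$. By Theorem \ref{thm:moments}, the joint moment
$$\E\prod_j\#\Hom\big(\cok((f_1\cdots f_j)^\circ(\sigma)),G_j\big)$$
therefore converges to the number of chains $H_1\ge\cdots\ge H_k$ with $H_j\le G_{\ge j}$. Take annihilators and identify each $G_j$ with its dual. The limit becomes the number of sequences $H'_j\le G_{\ge j}$ such that the projection of $H'_j$ to $G_{\ge j+1}$ lies in $H'_{j+1}$.

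Sorting these sequences by the projection of $H'_j$ to $G_j$ shows that the joint moments with $\Sur$ in place of $\Hom$ converge to the number of such sequences in which each $H'_j$ surjects onto $G_j$. This is the number $m_k(G_1,\ldots,G_k)$ of \cite{NVP}. By \cite[Theorems 7.2 and 9.1]{NVP}, convergence of the joint moments to these numbers implies convergence to the stated distribution.
\end{proof}

\begin{example}\label{ex:examples}
Let $A$ be irreducible over $\F_p[F]$. The determinant of its image over the commutative ring $\F_p[F/[F,F]]$ generates a Fitting ideal, so up to a monomial it depends only on $M_A$. Suppose that this determinant is nonzero, with Newton polytope $\Pi$.
\begin{itemize}
\item If $A$ is not aperiodic, then it is similar to some $\phi(u)$, so $\dim\Pi\le1$.
\item If $A$ is similar to $A^*$, then $\Pi$ is centrally symmetric.
\item The module $M_A$ has a square presentation over $K_A[F]$, so the determinant is a norm. Hence $\Pi$ is a translate of $[K_A:\F_p]$ times a lattice polytope.
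\end{itemize}
Irreducibility itself is a finite check, namely that $0$ and $\Gamma$ are the only critical subgroups. We give three instances, in which $\dim\Pi\ge2$ and $\Pi$ has an edge of lattice length one.

Let $f=c_0+\sum_sc_ss$, with $|S|\ge2$ and all coefficients nonzero. Take $V$ spanned by $1$ and $S$ modulo $f$, and $D_s=\langle1\rangle$. A nonzero invariant $W$ has $\dim\pi_sW=1$ for all $s$, so it is critical only if $W=\Gamma$. Thus Theorem \ref{thm:CL}(a) applies to $f$. After multiplying by a unit and changing basis, this covers sums of $d\ge3$ independent permutation matrices.

Let $f=x+g(y)$, where $g$ has degree $m\ge1$ and $g(0)\ne0$. Take $V=\langle1,y,\ldots,y^m\rangle$, $D_y=\langle1,\ldots,y^{m-1}\rangle$ and $D_x=\langle1\rangle$. A nonzero critical $W$ has $\dim\pi_xW=1$, so it contains $\ker\pi_y$. Invariance under the shift then gives $W=\Gamma$. Again part (a) applies.

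Let $f=c+\sum_s(s+s^{-1})$, with $|S|\ge2$. Take $V$ spanned by $1$ and the $s^{\pm1}$ modulo $f$, and $D_s=\langle s^{-1},1\rangle$. Let $W\ne0$ be invariant, and suppose that exactly $j$ of the spaces $\pi_sW$ have dimension two. Then the others have dimension one, and $\dim W\le\max(1,2j)$. So $W$ is critical only if $j=|S|$ and $W=\Gamma$. Thus part (b) applies.
\end{example}

\section{Ranks of arbitrary matrices over $\F_p$}\label{sec:fp}

Call a module \emph{negative} if all its nonzero quotient modules have $\chi<0$.

\begin{lemma}\label{lem:negative}
Let $N$ be negative and killed by $p$. As $n\to\infty$ through integers prime to $p$, we have $\P(\Sol_0(N)=0)\to1$.
\end{lemma}

\begin{proof}
The module $N$ satisfies \eqref{eq:dagger}, and $0$ is its only critical subgroup $W$. By the discussion after \eqref{eq:type}, with probability tending to $1$ every solution differs from a constant solution in at most $\delta n$ entries. By Proposition \ref{prop:sparse} with $N'=0$, with probability tending to $1$ every solution is then constant. A constant solution with sum zero vanishes, since $p\nmid n$.
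\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $A$ be a nonzero $d\times e$ matrix over $\F_p[F]$, and let $\rho=\rho(A)$. Consider factorizations $A=BA_0C$ in which $A_0$ has size $\rho\times\rho$. Such an $A_0$ is full. A composition series of $M_{A_0}$ gives a chain of row modules of rank $\rho$ which contain the rows of $A$, hence a chain of critical submodules of $M_A$. So the length of $M_{A_0}$ is bounded, and we choose a factorization which maximizes it.

Then $M_B$ is negative. Otherwise $B=B'B''$, where $B''$ has at most $\rho$ rows and these generate a proper submodule. Since $\rho(A)=\rho$, the matrix $B''$ is square, and replacing $A_0$ by $B''A_0$ increases the length. Taking adjoints, the same argument shows that $M_{C^*}$ is negative.

As $p\nmid n$, the representation $\F_p^n$ is the orthogonal sum of the constants and the vectors with sum zero. By Lemma \ref{lem:negative}, with probability tending to $1$ the matrix $B^\circ(\sigma)$ is injective and $C^\circ(\sigma)$ is surjective. On this event,
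$$n\rho-\rank A(\sigma)=\rho-\rank A(1)+\dim\ker A_0^\circ(\sigma).$$
Applying Theorem \ref{thm:main} with $a=p$ to integer lifts of the matrices $A_0$ attached to $A_1,\ldots,A_k$ proves the first statement.

For the second, let $\partial_i$ be the boundary matrices over $\F_p[F]$ of the $F$-cover of $Y$, and let $c_i$ be the number of $i$-cells of $Y$. The matrices $\partial_i(\sigma)$ compute the cohomology of $Y_n$. Put $b_i=c_i-\rho(\partial_i)-\rho(\partial_{i+1})$. Then
$$\dim H_i(Y_n;\F_p)-nb_i=\big(n\rho(\partial_i)-\rank\partial_i(\sigma)\big)+\big(n\rho(\partial_{i+1})-\rank\partial_{i+1}(\sigma)\big),$$
and the first statement applies to the two nonnegative terms on the right.
\end{proof}

\end{document}
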